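# The drag in a dilute random bed of fixed spheres: a proof of the Brinkman–Childress expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Stokes flow through an infinite random array of fixed spheres at small volume fraction φ. We prove that the mean drag per sphere, divided by the Stokes drag, is
$$1+\tfrac3{\sqrt2}\varphi^{1/2}+\tfrac{135}{64}\varphi\log\varphi+\mathsf C\varphi+O(\varphi^{26/25}),$$
where $\mathsf C$ is an explicit two-sphere integral. The result covers Poisson arrays and the hard-sphere Gibbs ensemble. The proof subtracts an explicit screened flow and applies to the remainder the gluing argument of Duerinckx and Gloria for the Clausius–Mossotti formula.

## 1. Problem and result

### Setting

Let $P$ be a simple stationary point process in $\mathbb R^3$ of intensity $\lambda>0$. Put $\varphi=\frac{4\pi}3\lambda$ and $\mathcal B=\bigcup_{x\in P}B_1(x)$. Overlaps are allowed.

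Let $\mathcal V$ be the space of stationary divergence-free fields $v\in H^1_{\rm loc}$ that vanish on $\mathcal B$ and satisfy $\mathbb E|\nabla v|^2<\infty$. Under hypothesis (H) below they are integrable (Lemma 4). The *resistance* is the symmetric matrix defined by
$$e\cdot\mathsf Re=\inf\{\mathbb E|\nabla v|^2:\ v\in\mathcal V,\ \mathbb Ev=e\}.\tag{1.1}$$
This is the variational form of the cell problem for Darcy's law; see [BK, RT]. The permeability is $\mathsf R^{-1}$, and $\mathsf Re/\lambda$ is the mean force per sphere at mean velocity $e$.

### Previous results

Brinkman [Br] predicted the correction $\frac3{\sqrt2}\varphi^{1/2}$ to Stokes' law by a self-consistent argument. Childress [Ch], Howells [Ho] and Hinch [Hi] obtained the term $\frac{135}{64}\varphi\log\varphi$ and a term of order φ, which Kim and Russel [KR] later re-evaluated. These derivations are formal.

To my knowledge, rigorous results for random arrays identify only the leading term $6\pi\lambda$.

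* The Brinkman equations with this coefficient were derived in [Rb, GH, CH].
* Giunti [Gi] derived Darcy's law with this coefficient for Poisson arrays.
* Höfer and Jansen [HJ] approximated the flow past $n$ independent spheres of radius $\sim1/n$ to order $n^{-b}$, for every $b<1$. In their scaling, Brinkman's correction has size $n^{-1}$.

Periodic arrays are well understood [Ha, Al, JLP], but there the first correction has order $\varphi^{1/3}$. For freely sedimenting spheres, a different problem, Duerinckx and Gloria [DG2] recently proved Batchelor's order-φ correction.

### Statement

Let $\rho_k$ be the correlation functions of $P$. The truncated functions $\rho_k^T$ are defined by $\rho_k=\sum_\pi\prod_{b\in\pi}\rho^T_{|b|}(x_b)$, where $\pi$ runs over the partitions of $\{1,\dots,k\}$. We assume that for all $k\ge2$,
$$\rho_k\le(A_1\lambda)^k,\qquad\int|\rho_k^T(0,x_2,\dots,x_k)|\,dx_2\cdots dx_k\le A_k\lambda^k.\tag{H}$$
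Put $g(y)=\lambda^{-2}\rho_2(0,y)$. Then $g$ is bounded and $g-1\in L^1$.

Let $\mathcal D$ be the space of divergence-free fields in $L^6(\mathbb R^3)$ with gradient in $L^2$, and let $K_y=B_1\cup B_1(y)$. The normalized drag matrix of two fixed spheres is defined by
$$12\pi\,e\cdot D(y)e=\min\Big\{\int|\nabla\phi|^2:\ \phi\in\mathcal D,\ \phi=e\text{ on }K_y\Big\}.$$

**Theorem 1.** *Assume (H). There are $\lambda_0>0$ and $C$, depending only on $(A_k)$, such that for $\lambda\le\lambda_0$,*
$$\Big|\frac{\mathsf R}{6\pi\lambda}-\Big(1+\frac3{\sqrt2}\varphi^{1/2}+\frac{135}{64}\varphi\log\varphi\Big)\mathrm{Id}-\varphi\,\mathsf C(g)\Big|\le C\varphi^{26/25}.$$
*Here $|\mathsf C(g)|\le C$ and, with γ Euler's constant,*
$$\mathsf C(g)=c_0\mathrm{Id}+\lim_{T\to\infty}\Big[\frac3{4\pi}\int_{B_T}g\,(D-\mathrm{Id})+\Big(\frac32T^2-\frac{27}8T+\frac{135}{32}\log T\Big)\mathrm{Id}\Big],$$
$$c_0=\frac{763}{128}+\frac{135}{32}\gamma+\frac{459}{64}\log3-\frac{135}{64}\log2 .$$

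What is new is the proof of all three corrections. In particular, the square-root and logarithmic terms do not depend on the statistics. No isotropy or separation of the spheres is assumed.

The Poisson process satisfies (H) with $g=1$. For hard spheres, write $d(|y|)=\frac13\operatorname{tr}D(y)$.

**Corollary 2.** *For the low-density hard-sphere Gibbs measure, the expansion holds with $\mathsf C=c_{\rm hs}\mathrm{Id}$, where*
$$c_{\rm hs}=c_0-\frac34+\frac{135}{32}\log2+3\int_2^\infty\Big(d(r)-1+\frac1r-\frac9{8r^2}+\frac{45}{32r^3}\Big)r^2\,dr .$$

*Remark.* The terms before the integral sum to $16.987\ldots$ A rough, non-rigorous quadrature based on the two-sphere series of [JO] gives $c_{\rm hs}\approx20.3$. The value usually quoted from [KR] is $16.456$, and I have not traced the source of the difference. Thus the theorem confirms the predicted square-root and logarithmic terms and proves a formula for the next one, but it does not confirm that number. Section 7 gives all the arithmetic behind the formula.

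### Method

The key idea of [DG1] is to compare the true solution, in energy, with a stationary field glued from local solutions. Rare clusters are treated crudely, and estimates on cells are converted into expectations.

Fixed spheres interact up to the screening length $\lambda^{-1/2}$, far beyond their Voronoi cells, so this cannot be applied directly. We first subtract three steps of a screened, centered method of reflections. What remains is a problem of Clausius–Mossotti type, whose dilute "inclusions" are the close pairs of spheres.

### Notation

Fix a unit vector $e$, and take λ small. A parameter $\kappa\simeq\lambda^{1/2}$ is defined in Section 2. We write $X\lessapprox Y$, or $X=\tilde O(Y)$, if $|X|\le C_\epsilon\kappa^{-\epsilon}Y$ for every $\epsilon>0$. For stationary fields, $\|v\|_p=(\mathbb E|v|^p)^{1/p}$ and $\|v\|=\|v\|_2$. We put $\langle x\rangle=(1+|x|^2)^{1/2}$.

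Under the Palm expectation $\mathbb E^0$ we write $P=P'\cup\{0\}$. The process $P'$ has correlation functions $\rho_{k+1}(0,\cdot)/\lambda$. For translation-covariant families of fields $\zeta_x$, Campbell's formula gives
$$\mathbb E\sum_{x\in P}\zeta_x=\lambda\,\mathbb E^0\!\int\zeta_0.\tag{1.2}$$

## 2. Screened kernels

Let $s$ be the uniform probability measure on the unit sphere. The Brinkman kernel $G_\mu$ has symbol $(|k|^2+\mu^2)^{-1}(\mathrm{Id}-\hat k\otimes\hat k)$. With $r=|x|$,
$$G_\mu(x)=\frac{\alpha(\mu r)\,\hat x\otimes\hat x+\beta(\mu r)(\mathrm{Id}-\hat x\otimes\hat x)}{4\pi r},\tag{2.1}$$
where
$$\alpha(\tau)=2\tau^{-2}\big(1-(1+\tau)e^{-\tau}\big)=1-\tfrac23\tau+O(\tau^2),\qquad\beta(\tau)=e^{-\tau}-\tfrac12\alpha(\tau)=\tfrac12-\tfrac23\tau+O(\tau^2).$$

Put $\Gamma_0=6\pi G_0*s$ and $M_0=\Gamma_0*s$. The matrix $\Gamma_0$ is Stokes' solution for one sphere. It equals $\mathrm{Id}$ in $B_1$. Outside $B_1$ its eigenvalues are
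$$\frac3{2r}-\frac1{2r^3}\quad\text{and}\quad\frac3{4r}+\frac1{4r^3}\ \text{(twice)}.\tag{2.2}$$

The kernel $G_\kappa$ has a non-integrable tail, which we remove by a Pauli–Villars subtraction:
$$G=\frac{G_\kappa-\kappa^2G_{\kappa^2}}{1-\kappa^2},\qquad\hat G(k)=\frac{|k|^2\mathrm{Id}-k\otimes k}{(|k|^2+\kappa^2)(|k|^2+\kappa^4)}.$$
Let $Y=e^{-\kappa^2r}/(4\pi r)$ and $\theta=\kappa^4Y$. Then
$$(-\Delta+\kappa^2)G=(\delta-\theta)\mathrm{Id}+\nabla^2Y,\qquad\operatorname{div}G=0,\qquad\int G=0,\qquad\int\theta=1.\tag{2.3}$$

Define $\Gamma=t\,G*s$ and $M=\Gamma*s$. Both are even and symmetric. We choose $t$ and κ so that
$$M(0)=\mathrm{Id},\qquad\kappa^2=\lambda t.\tag{2.4}$$
This is possible. We have $\frac13\operatorname{tr}G_\mu=e^{-\mu r}/(6\pi r)$, and under $s*s$ the radius has density $r/2$ on $[0,2]$. Hence $6\pi G_\mu*s*s(0)=\frac{1-e^{-2\mu}}{2\mu}\mathrm{Id}$. The first condition therefore gives $t=6\pi(1+\kappa+\kappa^2/3+O(\kappa^3))$, continuous in κ. The second then has a small solution, which satisfies
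$$\kappa^2=6\pi\lambda\Big(1+\frac3{\sqrt2}\varphi^{1/2}+\frac{15}4\varphi+O(\varphi^{3/2})\Big).\tag{2.5}$$

Let $\Phi(x)=\langle x\rangle^{-1}\langle\kappa x\rangle^{-2}e^{-\kappa^2|x|/2}$. Then
$$\int\Phi\lessapprox\kappa^{-2},\qquad\int\Phi^2\lesssim\kappa^{-1},\qquad\int\Phi^3\lessapprox1,\qquad\int\Phi^4\lesssim1.\tag{2.6}$$

By (2.1), $|\nabla^jG_\mu|\lesssim r^{-1-j}$, and the algebraic tails of $G_\kappa$ and $\kappa^2G_{\kappa^2}$ cancel. Using the first fact for $r\le1/\kappa$ and the second for $r\ge1/\kappa$, we get $|\nabla^jG|\lesssim r^{-j}\Phi$ for $r\ge1$ and $j\le2$. The expansions of α and β give $|G-G_0|\lesssim\kappa$ and $|\nabla(G-G_0)|\lesssim\kappa^2$. Since $\Gamma_0$ is Lipschitz and $s$ is even,
$$|\Gamma|+|M|+\langle x\rangle|\nabla\Gamma|+\langle x\rangle^2\big(|M-\Gamma|+|s*M-\Gamma|\big)\lesssim\Phi,\tag{2.7}$$
$$\|\Gamma-\Gamma_0\|_{W^{1,\infty}}\lesssim\kappa,\qquad\|\Gamma-\mathrm{Id}\|_{W^{1,\infty}(B_1)}\lesssim\kappa^2.\tag{2.8}$$
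The last bound holds because $|\nabla\Gamma|\lesssim\kappa^2$ in $B_1$ and $\int\Gamma\,ds=\mathrm{Id}$. Estimate (2.7) also holds for $\Gamma_0,M_0$, with $\langle x\rangle^{-1}$ in place of Φ.

## 3. Probabilistic estimates

For an integrable function $h(x_1,\dots,x_k)$, define the compensated sum
$$I_k[h](P)=\sum_{S\subset\{1,\dots,k\}}(-\lambda)^{k-|S|}\sum_{\substack{x_i\in P,\ i\in S\\ \text{distinct}}}\int h\prod_{i\notin S}dx_i,$$
with $I_0[h]=h$. For a Poisson process this is the Wiener–Itô integral [LP]. Related factorial series have been used for random dispersions by Markov [MK]. The definition gives
$$I_k[h](P)=\sum_{y\in P}I_{k-1}[h(y,\cdot)](P\setminus y)-\lambda\int I_{k-1}[h(y,\cdot)](P)\,dy,\tag{3.1}$$
$$I_k[h](P\cup y)=I_k[h](P)+\sum_{i=1}^kI_{k-1}[h|_{x_i=y}](P)\qquad(y\notin P).\tag{3.2}$$

An *edge function* is a function ω with $\int\omega=0$ that is bounded in modulus by a constant times some translate of Φ. An *admissible kernel* of order $k\ge1$ is a product of edge functions $\omega(x_i-x_j)$ over the edges of a connected loopless multigraph on $\{0,\dots,k\}$, where $x_0=0$. Constants below do not depend on the translates. We apply the next lemma componentwise to vector-valued linear combinations of such kernels.

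For kernels of the same order $k$, put
$$\langle h_1,h_2\rangle=\lambda^k\sum_{\sigma\in\mathfrak S_k}\int h_1\,(h_2\circ\sigma).$$
For kernels of different orders, put $\langle h_1,h_2\rangle=0$.

**Lemma 3.** *Let $X=\prod_{i=1}^qI_{k_i}[h_i]$, with $q\ge1$ and admissible kernels.*

*(a) We have $|\mathbb EX|+|\mathbb E^0X(P')|\lessapprox\kappa$. If the kernels depend on a parameter $y$ with uniform bounds, then for $L\ge1$,*
$$\mathbb E^0\sum_{y\in P'\cap B_L}X_y(P'\setminus y)=\tilde O(\lambda L^3\kappa).$$

*(b) Put $X_*=0$ if $q=1$, and $X_*=\langle h_1,h_2\rangle$ if $q=2$. In these cases,*
$$\mathbb EX=X_*+\tilde O(\kappa^3),\qquad\mathbb E^0X(P')=X_*+\mathbf 1_{\{\text{all }k_i=1\}}\,\lambda\int(g-1)\prod_ih_i+\tilde O(\kappa^3).$$

*(c) Suppose each graph is a path $0-1-\dots-k_i$ with $k_i\le3$, and drop the mean-zero condition on the edge $\{0,1\}$. Then $|\mathbb EX|\lessapprox1$. If $q=2$, the covariance of the two factors is $\langle h_1,h_2\rangle+\tilde O(\kappa^3)$.*

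**Proof.** *Expansion.* Multiply out the sums, and group the variables into *classes* of coinciding points. A class contains at most one variable from each factor. A variable integrated against $-\lambda\,dx$ forms its own class.

Take the expectation and expand each $\rho_k$ in truncated functions. This groups the classes into *blocks*, each weighted by $\rho^T$. A block consisting of a single variable has total weight $\lambda-\lambda=0$. So the expectation is a finite sum over diagrams without such blocks.

Under $\mathbb E^0$, the point $0$ also belongs to a block, called the *root*, whose weight is $\rho^T/\lambda$. Under $\mathbb E$, the root is the vertex $0$ alone.

Consider a diagram with $n$ non-root blocks and $n+j$ classes. Choose a base point in each non-root block. By (H), the weights have total mass $O(\lambda^{n+j})$ in the relative positions within blocks. Fix these relative positions. Edges inside a block are then bounded constants. The other edges form a connected multigraph on the blocks. If $n\ge1$, there are two cases.

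* *The multigraph is a tree.* It has a non-root leaf. Integration over the base point of that leaf gives zero.
* *It contains a cycle, possibly of length two.* Keep a spanning tree and one more edge, and bound the remaining edges by constants. Integrate out the pendant trees and apply Young's inequality on the cycle. The integral over base points is $O(\|\Phi\|_{L^2}^2\|\Phi\|_{L^1}^{n-1})$. By (2.6), the diagram is $\tilde O(\lambda^j\kappa)$.

If $n=0$, which occurs only under $\mathbb E^0$, then $j\ge1$ and the diagram is $O(\lambda^j)$.

(a) The first claim follows. For the second, take as root the union of the blocks containing $0$ or $y$, and fix $y$ along with the relative positions. The total mass of the weights acquires a factor $O(\lambda L^3)$. The rest is unchanged.

(b) The diagrams with $j=0$ are the complete pairings between the factors, and they sum to $X_*$. A diagram with $n=0$ and $j=1$ exists only if all $k_i=1$, and it gives the term with $g-1$. All others are $\tilde O(\kappa^3)$.

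(c) A spanning tree bounds every diagram by $C\lambda^n\|\Phi\|_{L^1}^n\lessapprox1$. For $q=2$, a tree diagram survives only if every non-root leaf is attached to the root. The root has two edges, so each path must then form its own block. This diagram equals the product of the means, since a set of at most three elements has no nontrivial partition without singletons. ∎

The same expansion gives, for any $h\in L^1\cap L^\infty$,
$$\mathbb E^0I_1[h](P')^2=\lambda\int gh^2+\iint\big(\rho_2^T(y,y')+\lambda^{-1}\rho_3^T(0,y,y')\big)h(y)h(y')\lesssim\lambda\big(\|h\|_{L^2}^2+\|h\|_{L^\infty}^2\big).\tag{3.3}$$

Because of large voids, there is no uniform Poincaré inequality. We use a weighted one, proved by radial integration in Voronoi cells as in [Dy, Gi].

**Lemma 4.** *Let $Z(x)=1+\lambda\operatorname{dist}(x,P)^3$. Then $\|Z\|_p\le C_p$ for all $p<\infty$, and*
$$\lambda\|v/Z\|^2\le\|\nabla v\|^2\qquad(v\in\mathcal V).$$
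*In particular, $\|v\|_p<\infty$ for $p<2$.*

**Proof.** Let $p$ be an integer and $\lambda r^3\ge1$. Each diagram for $\mathbb EI_1[\mathbf 1_{B_r}]^{2p}$ has at most $p$ blocks, each contributing $O(\lambda r^3)$. Markov's inequality gives $\mathbb P(P\cap B_r=\emptyset)\le C_p(\lambda r^3)^{-p}$. This bounds the moments of $Z$.

Take a ray from $x\in P$ that leaves the Voronoi cell of $x$ at distance $\bar r$. On this ray $v=0$ for $r<1$. Since $\int_1^\infty\tau^{-2}d\tau=1$, Cauchy–Schwarz gives
$$|v(r)|^2\le\int_0^{\bar r}|\nabla v|^2\tau^2d\tau\qquad(r<\bar r).$$
Multiply by $\lambda r^2(1+\lambda r^3)^{-2}$, whose integral is $1/3$. Integrate over $r$ and over directions, and apply (1.2). ∎

## 4. An approximate flow

Define $u=u_0+u_1+u_2+u_3$, where $u_0=e$ and
$$u_k(x)=(-1)^kI_k\big[\Gamma(x-x_1)M(x_1-x_2)\cdots M(x_{k-1}-x_k)e\big].$$
This field is stationary and divergence-free. By Lemma 3, $u$ and $\nabla u$ have all moments, and
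$$\|u_k\|^2\lessapprox\kappa^k.\tag{4.1}$$

For $y\in P$, put $a_y=\sum_{k=0}^2(s*u_k)(y;P\setminus y)$. By (3.1) and (2.4),
$$u=e-G*F,\qquad F=f-\kappa^2s*s*(e+u_1+u_2),\qquad f=t\sum_{y\in P}a_y\,s(\cdot-y).$$
Each $u_k$ with $k\ge1$ is a convolution of $G$ with a stationary measure. Hence $\mathbb Eu_k=0$ and $\mathbb Eu=e$.

The mean of $f$ is $\bar f=\kappa^2\mathbb E^0a_0$, so $\mathbb E\,\theta*F=\bar f-\kappa^2e$. Now (2.3) yields
$$-\Delta u+\nabla p=\bar f-f+\eta,\qquad\eta=\eta_1+\eta_2,\tag{4.2}$$
with the centered residuals
$$\eta_1=-\kappa^2u_3+\theta*F-\mathbb E\,\theta*F,\qquad\eta_2=\kappa^2(s*s-\delta)*(u_1+u_2).$$
The pressure $p=\operatorname{div}(Y*F)$ is stationary. It has all moments, being a sum of compensated sums with bounded, exponentially decaying kernels.

Put $m=(s*u)(0)$ and
$$J=\bar f\cdot e+\kappa^2\,\mathbb E^0[a_0\cdot m]+\mathbb E[\eta\cdot u].$$

**Lemma 5.** *Let $v\in\mathcal V$ with $\mathbb Ev=e$, and let $w=u-v$. Then*
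$$\|\nabla v\|^2=J+\|\nabla w\|^2-2\,\mathbb E[\eta\cdot w],\tag{4.3}$$
$$|\mathbb E[\eta\cdot w]|\lessapprox\kappa^{5/2}\big(\|\nabla w\|+\kappa\|w/Z\|\big).\tag{4.4}$$

**Proof.** Take a deterministic $\chi\in C_c^\infty$ with $\int\chi=1$. Test (4.2) with $\chi v$ and with $\chi u$, and take expectations. All terms are integrable by Lemma 4, and those containing $\nabla\chi$ vanish by stationarity. Thus
$$\mathbb E[\nabla u:\nabla v]=\bar f\cdot e+\mathbb E[\eta\cdot v],\qquad\|\nabla u\|^2=\bar f\cdot e-\kappa^2\mathbb E^0[a_0\cdot m]+\mathbb E[\eta\cdot u].$$
Inserting these into $\|\nabla v\|^2=\|\nabla w\|^2+2\mathbb E[\nabla u:\nabla v]-\|\nabla u\|^2$ gives (4.3).

The field $-\kappa^{-2}\theta*F$ is obtained from $u_1+u_2+u_3$ by replacing Γ with $\Theta=\kappa^{-2}t\,\theta*s$. This kernel satisfies $|\Theta|\lesssim\Phi$ and $\|\Theta\|_{L^2}\lesssim\kappa$. Lemma 3(c) and (4.1) give
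$$\|\eta_1\|\lessapprox\kappa^{7/2},\qquad\|\eta_1\|_4\lessapprox\kappa^2.\tag{4.5}$$
Interpolation and the moment bounds on $Z$ then give $\|Z\eta_1\|\lessapprox\kappa^{7/2}$, which handles $\eta_1$.

For $\eta_2$, move the convolution onto $w$. Then use (4.1) and $\|s*s*w-w\|\le2\|\nabla w\|$. ∎

We next expand $u$ around a typical sphere. Under $\mathbb E^0$, let $u_k'=u_k(\cdot\,;P')$ and $b_k=(s*u_k')(0)$, so that $a_0=e+b_1+b_2$. By (3.2),
$$u(x)=e+\sum_{k=1}^3u_k'(x)-\Gamma(x)a_0+\ell_1(x)+\ell_2(x).\tag{4.6}$$
Here, with compensated sums over $P'$ in the variables $y,y'$,
$$\ell_1(x)=I_1[\Gamma(x-y)M(y)e],\qquad\ell_2(x)=-I_2\big[\Gamma(x-y)\big(M(y)+M(y-y')\big)M(y')e\big].$$
For $|x|\le1$, the kernels of $\ell_2$ and $\nabla\ell_2$ have squared $L^2$ norm $O(\int\Phi^4\int\Phi^2)=O(\kappa^{-1})$, by Young's inequality. Lemma 3(b) gives
$$\mathbb E^0\big(|\ell_2(x)|^2+|\nabla\ell_2(x)|^2\big)\lessapprox\kappa^3\qquad(|x|\le1).\tag{4.7}$$

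**Lemma 6.** *With $S_0=M_0-M_0^2+M_0^3$,*
$$J=\kappa^2+6\pi\lambda^2\int e\cdot\big[(1-g)S_0+M_0^2-\Gamma_0^2-M^3\big]e+O(\lambda^2\kappa^{1/4}).$$

**Proof.** Average (4.6) over the unit sphere. Since $M(0)=\mathrm{Id}$,
$$m=b_3+I_1[M^2e]+(s*\ell_2)(0).$$
Also $b_1=-I_1[Me]$. Apply Lemma 3(b) to each term of $e\cdot a_0+a_0\cdot m$. Apart from the first-order terms, the only contribution that is not $\tilde O(\kappa^3)$ is $b_2\cdot(s*\ell_2)(0)$. By Cauchy–Schwarz and (4.7), its mean is $\tilde O(\kappa\cdot\kappa^{3/2})$. Therefore
$$\mathbb E^0[e\cdot a_0+a_0\cdot m]=1+\lambda\int e\cdot\big[(g-1)(M^2-M)-gM^3\big]e+\tilde O(\kappa^{5/2}).$$

By (4.1) and (4.5), $\mathbb E[\eta_1\cdot(u_2+u_3)]=\tilde O(\kappa^{9/2})$. By Lemma 3(b) and (c),
$$|\mathbb E[\eta_1\cdot u_1]|\lessapprox\kappa^2\big(\kappa^3+\lambda\|\Theta\|_{L^2}\|\Gamma\|_{L^2}\big)\lesssim\kappa^{9/2}.$$

The field $\kappa^{-2}\eta_2$ is obtained from $u_1+u_2$ by replacing Γ with $s*M-\Gamma$, whose $L^2$ norm is $O(1)$. In its pairing with $u$, the second-order term is thus $O(\lambda^2\kappa^{-3/2})$. Since $\int(s*M)e\cdot\Gamma e=\int|Me|^2$, we get
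$$\kappa^{-2}\mathbb E[\eta_2\cdot u]=\lambda\int e\cdot(M^2-\Gamma^2)e+O(\kappa^{5/2}).$$

Add these formulas and make three replacements.

* In the terms weighted by $g-1\in L^1$, replace $M$ with $M_0$. This changes the integral by $O(\kappa)$.
* Replace $M^2-\Gamma^2$ with $M_0^2-\Gamma_0^2$. By (2.7) and (2.8), this changes the integral by $O(\int\min(\kappa,\langle x\rangle^{-4}))=O(\kappa^{1/4})$.
* The whole integral is $\tilde O(1)$, so its prefactor $\kappa^2\lambda$ may be replaced with $6\pi\lambda^2$. ∎

## 5. The error in the boundary condition

We use the following localization.

**(E)** *Suppose $\bigcup_{x\in S}B_1(x)\subset B_T$, and $v\in H^1(B_T)$ is divergence-free. Then there is a divergence-free field ζ, supported in $\bigcup_{x\in S}B_2(x)$ and equal to $v$ on $\bigcup_{x\in S}B_1(x)$, with $\|\zeta\|_{H^1}\lesssim T^2\|v\|_{H^1(B_T)}$.*

To see this, rescale to the unit ball. Extend $v$ to a compactly supported divergence-free field using Bogovskii's operator [Ga, §III.3], and take its Biot–Savart potential. Scaling back gives $v=\operatorname{curl}\Psi$ on $B_T$, with $\|\Psi\|_{H^2(B_{3T})}\lesssim T^2\|v\|_{H^1(B_T)}$. Set $\zeta=\operatorname{curl}(\chi\Psi)$, where χ is the indicator of $\bigcup_{x\in S}B_{3/2}(x)$ mollified at scale $1/4$.

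Near a pair $\{0,y\}$, the field $u$ will be close to
$$W_y(x)=e-\big(\Gamma_0(x)+\Gamma_0(x-y)\big)(e-M_0(y)e).$$
Let $\psi_y$ minimize $\int|\nabla\psi|^2$ among $\psi\in\mathcal D$ with $\psi=W_y$ on $K_y$. Call the minimum $\mathcal E(y)$.

**Lemma 7.** *We have*
$$\mathcal E(y)=12\pi\,e\cdot(D-\mathrm{Id}+S_0)(y)\,e,\qquad0\le\mathcal E(y)\lesssim\langle y\rangle^{-4}.\tag{5.1}$$
*If $L\ge1$, $|y|\le L$ and $T\ge8L$, there is a divergence-free $\psi_y^T\in H_0^1(B_T)$, equal to $\psi_y$ on $B_{T/2}$, such that*
$$\int|\nabla(\psi_y-\psi_y^T)|^2+\int_{|x|>T}|\nabla\psi_y|^2\lesssim\frac LT\,\mathcal E(y).\tag{5.2}$$

**Proof.** Write $M_0=M_0(y)$ and $\xi=e-M_0e$. For $\phi\in\mathcal D$,
$$\int\nabla W_y:\nabla\phi=-6\pi\,\xi\cdot\big(s*\phi(0)+s*\phi(y)\big).$$
The fields $U\in e+\mathcal D$ vanishing on $K_y$ are exactly the fields $W_y-\psi$, with ψ a competitor for $\mathcal E(y)$. Use the formula with $\phi=U-e$ and with $\phi=W_y-e$. Their averages on either sphere are $-e$ and $-e+M_0^2e$, respectively. This gives
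$$\int|\nabla U|^2-\int|\nabla\psi|^2=2\int\nabla W_y:\nabla U-\int|\nabla W_y|^2=12\pi\,\xi\cdot(e+M_0^2e).$$
Minimizing proves the identity.

On $B_1$,
$$W_y(x)=(M_0(y)-\Gamma_0(x-y))e+\Gamma_0(x-y)M_0(y)e.$$
This is $O(\langle y\rangle^{-2})$ in $W^{1,\infty}$, and the same holds on $B_1(y)$. To bound $\mathcal E$, apply (E) to each ball if $|y|\ge4$, and to their union otherwise.

Outside $B_{2L}$, the field $\psi_y$ solves the homogeneous Stokes equations. Extending the pressure by zero, we have $\psi_y=G_0*\mathfrak f$, where $\mathfrak f$ is supported in $\overline{B_{2L}}$ and $\|\mathfrak f\|_{\dot H^{-1}}\lesssim\mathcal E(y)^{1/2}$. Pairing $\mathfrak f$ with $G_0(x-\cdot)$ cut off to $B_{3L}$ gives
$$|\psi_y(x)|+|x||\nabla\psi_y(x)|\lesssim(L\mathcal E(y))^{1/2}|x|^{-1}\qquad(|x|\ge4L).$$
Cut $\psi_y$ off in $B_T\setminus B_{T/2}$ and correct the divergence with Bogovskii's operator. This proves (5.2). ∎

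From now on, $L=\kappa^{-1/12}$. A point of $P$ is *single* if no other point lies within distance $L$ of it.

**Lemma 8.** *Uniformly in $x\in\mathbb R^3$, and for every $p<\infty$,*
$$\mathbb E^0\big(|u(x)|^p+|\nabla u(x)|^p\big)\le C_p,\tag{5.3}$$
$$\mathbb E^0\big[\mathbf 1_{0\text{ single}}\,\|u\|_{H^1(B_1)}^2\big]\lesssim\lambda/L,\tag{5.4}$$
$$\mathbb E^0\sum_{y\in P'\cap B_L}\big(|u-W_y|^2+|\nabla(u-W_y)|^2\big)(x)\lessapprox\lambda L^3\kappa.\tag{5.5}$$

**Proof.** Estimate (5.3) follows from (4.6) and Lemma 3(a).

For (5.4), rewrite (4.6) on $B_1$ as
$$u=(u_1'-b_1+\ell_1)+(u_2'-b_2)+u_3'+\ell_2+(\mathrm{Id}-\Gamma)a_0.$$
Each of the last four terms has mean square $\tilde O(\kappa^3)$ in $H^1(B_1)$, by Lemma 3(b), (4.7) and (2.8). For $u_2'-b_2$ we use that its first edge, $\Gamma(x-y)-M(y)$, and the $x$-gradient of that edge are $O(\langle y\rangle^{-2})$.

The first term is $I_1[h_x]$, with $|h_x(y)|+|\nabla_xh_x(y)|\lesssim\langle y\rangle^{-2}$. If $0$ is single, then
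$$I_1[h_x]=I_1[h_x\mathbf 1_{|y|>L}]-\lambda\int_{B_L}h_x .$$
By (3.3), the right side has mean square $O(\lambda/L+\lambda^2L^2)$ in $H^1(B_1)$. This proves (5.4).

For (5.5), apply (3.2) at both $0$ and $y$. The terms with no free variable sum to
$$e-(\Gamma(x)+\Gamma(x-y))(e-M(y)e).$$
By (2.8), this is $W_y+O(\kappa)$ in $W^{1,\infty}$. Every other term is a bounded multiple of an admissible compensated sum over $P'\setminus y$, since freezing a variable merges it into the root. Lemma 3(a) concludes the proof. ∎

## 6. A Clausius–Mossotti argument for pairs

Put $Q=\frac12\lambda^2\int g\,\mathcal E$. By (5.1), $Q\lesssim\lambda^2$.

**Proposition 9.** $\;e\cdot\mathsf Re=J+Q+\tilde O(\lambda^2/L)$.

**Proof.** A *close pair* is a set $\{x,x+y\}\subset P$ with $|y|\le L$. We take $y$ lexicographically positive, call $x$ the base, and use coordinates centered at $x$. Let $\Sigma[\cdot]$ denote the expected sum per unit volume over close pairs. Since $g$ and $\mathcal E$ are even,
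$$\Sigma[1]\lesssim\lambda^2L^3,\qquad0\le Q-\Sigma[\mathcal E]\lesssim\lambda^2/L.\tag{6.1}$$

For each close pair, (E) with $T=2L$ gives a field ζ equal to $u-W_y$ on $K_y$. By (5.5),
$$\Sigma\big[\|\zeta\|_{H^1}^2\big]\lessapprox L^4\cdot L^3\cdot\lambda^2L^3\kappa=\lambda^2/L^2.\tag{6.2}$$

**Step 1: upper bound.** Call a close pair *good* if no third point lies within $3L^3$ of its base. Call a point *bad* if it is neither single nor in a good pair. We define a stationary field $z$ as a sum of three kinds of pieces. Their supports are pairwise disjoint.

*Single points.* Apply (E) to $u$ on the unit ball around the point. By (1.2) and (5.4), these pieces contribute $O(\lambda^2/L)$ to $\|z\|^2+\|\nabla z\|^2$.

*Good pairs.* Use $\psi_y^T+\zeta$ with $T=L^3$. By (5.2), (6.1) and (6.2), these pieces contribute at most $(Q^{1/2}+\tilde O(\lambda/L))^2$ to $\|\nabla z\|^2$. By Poincaré's inequality in $B_T$, they contribute $O(L^6\lambda^2)$ to $\|z\|^2$.

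*Bad points.* A bad point has two other points within distance $4L^3$. Hence
$$\mathbb P^0(0\text{ bad})\lesssim\lambda^2L^{18}\lesssim\lambda L^{-6}.$$
Consider the components of $\bigcup_{x\text{ bad}}B_2(x)$. Let $N$ be the diameter of the component of $0$, with $N=0$ if $0$ is not bad. By (H), the expected number of self-avoiding chains of $n$ steps of length at most $4$, starting from $0$, is at most $A_1(A_1\lambda|B_4|)^n$. So all components are bounded, and $N$ has bounded moments of every order.

Apply (E) to $u$ on each component, with the ball centered at its lexicographically first point. We have
$$\|u\|^2_{H^1(B_N)}\le\langle N\rangle^4\int\langle x\rangle^{-4}(|u|^2+|\nabla u|^2),$$
and the right side has bounded moments by (5.3). By Hölder's inequality, these pieces contribute to $\|z\|^2+\|\nabla z\|^2$ at most
$$C\lambda\,\mathbb E^0\big[\mathbf 1_{0\text{ bad}}\,N^4\|u\|_{H^1(B_N)}^2\big]\lessapprox\lambda^2L^{-6}.$$

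Altogether, $z$ is divergence-free, $z=u$ on $\mathcal B$, and
$$\|\nabla z\|^2\le Q+\tilde O(\lambda^2/L),\qquad\|z\|\lesssim\kappa.\tag{6.3}$$
Each piece is compactly supported and divergence-free, so it has integral zero. Hence $\mathbb Ez=0$ by (1.2), and $u-z$ is a competitor in (1.1). Lemma 5 gives
$$e\cdot\mathsf Re\le\|\nabla(u-z)\|^2\le J+Q+\tilde O(\lambda^2/L).$$

**Step 2: an a priori estimate.** Let $v$ be any competitor with $\|\nabla v\|\le\|\nabla(u-z)\|$, and put $w=u-v$. Since $w-z\in\mathcal V$, Lemma 4 and (6.3) give
$$\kappa\|w/Z\|\lesssim\|\nabla w\|+\lambda.$$
Lemma 5 then gives $\|\nabla w\|^2\le C\lambda^2+\tilde O(\kappa^{5/2})(\|\nabla w\|+\lambda)$. Consequently,
$$\|\nabla w\|\lesssim\lambda,\qquad\|w/Z\|\lesssim\kappa,\qquad\|\nabla v\|^2=J+\|\nabla w\|^2+\tilde O(\kappa^{9/2}).\tag{6.4}$$

**Step 3: lower bound.** Call a close pair *lonely* if no other close pair has its base within $2/\kappa$ of its own base. Count separately the cases where the two pairs share a point and where they do not. By (H), the non-lonely pairs have density
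$$O(\lambda^3L^6+\lambda^4L^6\kappa^{-3})=O(\lambda^2L^{-6}).$$
Let $\Sigma'$ denote the sum restricted to lonely pairs. Then $Q':=\Sigma'[\mathcal E]\ge Q-C\lambda^2/L$.

The balls of radius $1/\kappa$ around the bases of lonely pairs are disjoint. Their union $U$ satisfies $\mathbb P(0\in U)\lesssim\kappa L^3$.

Fix a lonely pair. Let $\hat B=B_{1/\kappa}$, and let $\bar w$ be the average of $w$ over $\hat B$. By Poincaré's inequality and scaling, $w-\bar w$ extends from $\hat B$ to some $\tilde w\in\mathcal D$ with $\|\nabla\tilde w\|_{L^2}\lesssim\|\nabla w\|_{L^2(\hat B)}$. Since $w=u$ on $\mathcal B$, the field
$$\phi=\tilde w+\Gamma_0\big(\cdot/(2L)\big)\bar w-\zeta\in\mathcal D$$
equals $W_y$ on $K_y$. Minimality of $\psi_y$ gives $\mathcal E=\int\nabla\psi_y:\nabla\phi$. Using (5.2) outside $\hat B$, we obtain
$$\mathcal E\le\mathcal E^{1/2}\Big[(1+C\sqrt{L\kappa})\|\nabla w\|_{L^2(\hat B)}+\|\nabla\zeta\|_{L^2}+CL^{1/2}|\bar w|\Big].$$

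Apply $\Sigma'$ to this inequality. By disjointness and (1.2), $\Sigma'[\|\nabla w\|^2_{L^2(\hat B)}]\le\|\nabla w\|^2$. By (6.4) and the moment bounds on $Z$,
$$L^{1/2}\Sigma'[|\bar w|]\lesssim L^{1/2}\kappa^3\|w/Z\|\,\|Z\mathbf 1_U\|\lessapprox L^2\kappa^{9/2}\lesssim\lambda^2L^{-4}.$$
Cauchy–Schwarz and (6.2) now yield
$$Q'\le Q'^{1/2}\big(\|\nabla w\|+\tilde O(\lambda/L)\big)+\tilde O(\lambda^2L^{-4}).$$
By Young's inequality, $\|\nabla w\|^2\ge Q-\tilde O(\lambda^2/L)$. Together with (6.4), this proves the lower bound. ∎

## 7. Evaluation of the constants

**Proof of Theorem 1.** Proposition 9, Lemma 6 and (5.1) hold for every unit vector $e$. Together they give
$$\mathsf R=\kappa^2\mathrm{Id}+6\pi\lambda^2\int\big[g(D-\mathrm{Id})+M_0-\Gamma_0^2+M_0^3-M^3\big]+\tilde O(\lambda^2\kappa^{1/12}).\tag{7.1}$$
The integral converges absolutely. We compute it over $B_T$ and let $T\to\infty$. Each term after the first integrates to a multiple of the identity. Write $[A]_T=\frac3{4\pi}\int_{B_T}\frac13\operatorname{tr}A$.

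*Linear term.* We have $\frac13\operatorname{tr}M_0=|x|^{-1}*s*s$. This equals $1-r/4$ for $r\le2$ and $1/r$ for $r\ge2$. Hence
$$[M_0]_T=\tfrac32T^2-1.\tag{7.2}$$

*Quadratic term.* By (2.2), $\frac13\operatorname{tr}\Gamma_0^2$ equals $1$ for $r\le1$, and $\frac9{8r^2}-\frac1{4r^4}+\frac1{8r^6}$ for $r\ge1$. Hence
$$[\Gamma_0^2]_T=\tfrac{27}8T-3+O(1/T).\tag{7.3}$$

*Cubic term.* We may replace $M_0^3-M^3$ with $(6\pi)^3(G_0^3-G_\kappa^3)$, at a cost of $O(\kappa^{1/2})$ in $L^1$. Indeed, for $r\le\kappa^{-1/2}$ both expressions are $O(\kappa r^{-2})$. For larger $r$, use
$$|M_0-6\pi G_0|\lesssim r^{-3},\qquad|M-6\pi G_\kappa|\lesssim r^{-3}+\kappa r^{-1},\qquad|M|+|G_\kappa|\lesssim r^{-1}\langle\kappa r\rangle^{-2}.$$
By (2.1),
$$[M_0^3-M^3]_T=\frac{27}8\int_0^{\kappa T}\Big(\frac54-\alpha^3-2\beta^3\Big)\frac{d\tau}\tau+O(\kappa^{1/2}).$$
Expanding gives $\alpha^3+2\beta^3=6\tau^{-6}+\sum_{c,n}p_{c,n}\tau^{-n}e^{-c\tau}$, with the following coefficients.

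| $p_{c,n}$ | $n=6$ | $5$ | $4$ | $3$ | $2$ | $1$ | $0$ |
|---|---|---|---|---|---|---|---|
| $c=1$ | −18 | −18 | 6 | 0 | 0 | 0 | 0 |
| $c=2$ | 18 | 36 | 6 | −12 | −6 | 0 | 0 |
| $c=3$ | −6 | −18 | −12 | 6 | 12 | 6 | 2 |

As $\epsilon\to0$, the constant term in the expansion of $\int_\epsilon^\infty\tau^{-n-1}e^{-c\tau}d\tau$ is
$$\frac{(-c)^n}{n!}(H_n-\gamma-\log c),\qquad H_n=\sum_{i=1}^n\frac1i .$$
The numbers $p_{c,n}(-c)^n/n!$ have row sums $\frac38,0,\frac78$. Their column sums are $-\frac92,27,-\frac{145}4,-11,42,-18,2$. Weighted by $H_n$, the column sums add up to $-\frac1{16}$. Therefore
$$\int_\epsilon^\infty(\alpha^3+2\beta^3)\frac{d\tau}\tau=-\frac54\log\epsilon-\frac1{16}-\frac54\gamma-\frac78\log3+o(1).$$
It follows that, as $T\to\infty$,
$$[M_0^3-M^3]_T=\frac{135}{32}\big(\log(\kappa T)+\gamma\big)+\frac{27}{128}+\frac{189}{64}\log3+O(\kappa^{1/2})+o(1).\tag{7.4}$$

Insert (2.5) and (7.2)–(7.4) into (7.1), using $\log\kappa=\frac12\log(\frac92\varphi)+O(\kappa)$. This gives the stated expansion, with
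$$c_0=\frac{15}4-1+3+\frac{27}{128}+\frac{135}{32}\gamma+\frac{189}{64}\log3+\frac{135}{64}\log\frac92 .$$
The error is $\tilde O(\varphi^{1+1/24})=O(\varphi^{26/25})$.

Finally, (5.1) shows that $D$ is bounded and that
$$d(r)=1-\frac1r+\frac9{8r^2}-\frac{45}{32r^3}+O(r^{-4}).\tag{7.5}$$
The spherical average of $D$ is $d(r)\mathrm{Id}$, and $g-1\in L^1$. So the limit defining $\mathsf C(g)$ exists and is bounded in terms of $A_2$. ∎

**Proof of Corollary 2.** We use the classical low-activity theory of hard spheres ([Ru, Ch. 4], [Pe]). At small activity $\mathfrak z$, one has $\rho_k\le\mathfrak z^k$ and
$$\rho_k^T(x_1,\dots,x_k)=\sum_{n\ge0}\frac{\mathfrak z^{k+n}}{n!}\int U_{k+n}\,dx_{k+1}\cdots dx_{k+n}.$$
The Ursell functions satisfy $U_1=1$, $U_2(0,y)=-\mathbf 1_{|y|<2}$, and the tree bound $\int|U_n(0,\cdot)|\le n^{n-2}|B_2|^{n-1}$.

Hence $\lambda=\mathfrak z+O(\mathfrak z^2)$, hypothesis (H) holds with absolute constants, and $\|g-\mathbf 1_{|y|\ge2}\|_{L^1}\lesssim\lambda$. Since $D$ is bounded, $\mathsf C(g)=\mathsf C(\mathbf 1_{|y|\ge2})+O(\lambda)$. Integrating the explicit terms of (7.5) over $2\le r\le T$ gives the formula for $c_{\rm hs}$. ∎
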